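\documentclass[leqno,twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}\ }

\begin{document}

\title[Uniqueness for the subelliptic $\infty$- and $p$-Laplacians]
{Uniqueness for the subelliptic $\infty$- and $p$-Laplacians\\
and Tug-of-War games with Optimal Stopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the comparison principle for viscosity solutions of the $p$-Laplace
equation, $2\le p\le\infty$, associated with an arbitrary system of smooth
vector fields satisfying H\"ormander's condition. For $p=\infty$ this removes
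the group structure from the subelliptic version of Jensen's uniqueness
theorem. The proof converts viscosity sub- and supersolutions into sub- and
supersolutions of the Wald-Bellman equation of a tug-of-war game with optimal
stopping. For finite $p$ we show that viscosity supersolutions are weak
supersolutions. Obstacles are allowed, and the values of the games converge.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma_1,\ldots,\sigma_m$ be smooth vector fields on $\R^N$, let $\sigma$
be the $N\times m$ matrix with these columns, and write
$X_i=\sigma_i\cdot\nabla$ and $Xv=\sigma^T\nabla v$. The linear operator:
$$\Delta_2v=\dv(\sigma Xv)$$
may degenerate at every point, and yet its viscosity theory is well understood.
Doubling of variables applies as soon as the coefficients are Lipschitz
\cite{CIL}, viscosity and distributional solutions agree \cite{I}, and the
obstacle problem is solved by stopping the associated diffusion at the best
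possible time \cite{OR}.

Our goal is to obtain such a theory for the nonlinear operators:
\begin{equation}\label{ops}
\Delta_pv=\dv\big(\sigma|Xv|^{p-2}Xv\big),\quad 2\le p<\infty,\qquad\quad
\Delta_\infty v=\sum_{i,j=1}^mX_iv\,X_jv\,X_iX_jv.
\end{equation}
Throughout, $\sigma$ and its derivatives up to order two are bounded, and the
fields $X_i$ together with their iterated commutators span $\R^N$ at each point
(H\"ormander's condition). The set $\Omega\subset\R^N$ is open and bounded. A
H\"ormander system given only near $\bar\Omega$ can be brought to this form by
cutting it off and adding fields that vanish near $\bar\Omega$.

The Carnot-Carath\'eodory distance $d(x,y)$ is the least time needed to go from
$x$ to $y$ along a curve with $\gamma'=\sigma(\gamma)h$ and $|h|\le1$. It is a
geodesic distance that induces the Euclidean topology, and its closed balls
$\bar B_r(x)$ are compact.

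\smallskip

\textbf{Viscosity solutions:} An upper semicontinuous function $u$ satisfies
$\Delta_pu\ge0$ at $x$ if $\Delta_p\phi(x)\ge0$ for every
$\phi\in\mathcal C^2$ such that $u-\phi$ has a local maximum at $x$. It is a
subsolution in an open set if this holds at each point of the set. The
inequality $\Delta_pv\le0$ means that $\Delta_p(-v)\ge0$, and it defines
supersolutions. A solution is both a sub- and a supersolution.

\smallskip

The basic question is whether a solution is determined by its boundary values.
In the Euclidean case the answer is affirmative, by Jensen \cite{J} for
$p=\infty$ and by Juutinen, Lindqvist and Manfredi \cite{JLM} for $p<\infty$.
For $p=\infty$, Jensen's theorem was extended to the Heisenberg group and to
Grushin-type spaces by Bieske \cite{B1,B2}, and to all Carnot groups by Wang
\cite{W}. The case of invertible $\sigma\sigma^T$ is covered by the work of Yu
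\cite{Y}. For finite $p$ there are results in the Heisenberg group \cite{B3}
and in Carnot groups \cite{BF}.

For a general H\"ormander system, uniqueness for $p=\infty$ was left open in
\cite{W} and \cite{DMV}. To our knowledge it has remained open, and so has the
case $2<p<\infty$. The difficulty is that the coefficients in (\ref{ops})
depend on $\sigma(x)^Tq$, where the Euclidean gradient $q$ produced by doubling
of variables is unbounded. In a group, one avoids this by using the group
translations. Our main result requires no symmetry.

\begin{theorem}\label{main}
Let $2\le p\le\infty$ and let $\Psi\le\Phi$ be bounded continuous functions on
$\R^N$. Let $u$ and $-v$ be bounded and upper semicontinuous on $\bar\Omega$,
with $u\le\Phi$, $v\ge\Psi$, and:
$$\Delta_pu\ge0\ \mbox{ at all points of }\Omega\cap\{u>\Psi\},\qquad
\Delta_pv\le0\ \mbox{ at all points of }\Omega\cap\{v<\Phi\}.$$
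If $u\le v$ on $\partial\Omega$, then $u\le v$ in $\Omega$. In particular,
$\Delta_pu=0$ has at most one viscosity solution $u\in\mathcal C(\bar\Omega)$
with given boundary values.
\end{theorem}

The last assertion follows by taking $-\Psi=\Phi$ equal to a large constant.

Our second result uses the idea of Lewicka and Manfredi \cite{LM}, who replaced the
Euclidean obstacle problem by the Wald-Bellman equation of a tug-of-war game in
which a player may stop. Tug-of-war was introduced in \cite{PSSW,PS}. Other
versions with stopping appear in \cite{MRS,CLM}, and a version in the
Heisenberg group in \cite{LMR}. Put $\alpha=\frac{p-2}{p+m}$, with $\alpha=1$
when $p=\infty$, and $\beta=1-\alpha$. Let
$\mathfrak b=\frac{1}{2(m+2)}\dv(\sigma\sigma^T)$.

\smallskip

\textbf{The game with step $r$:} When the token is at $x$, Player I may stop
and collect $\Psi(x)$ from Player II. If Player I declines, Player II may stop
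and pay $\Phi(x)$. Otherwise the token moves. With probability $\alpha/2$ each,
one of the players chooses its new position in $\bar B_r(x)$. With probability
$\beta$ it goes to $x+r\sigma(x)h+r^2\mathfrak b(x)$, where $h$ is uniform in
the unit ball of $\R^m$. If nobody ever stops, the payoff is $\inf\Psi$.
Strategies, including the stopping decisions, are Borel functions of the
history. The corresponding Wald-Bellman equation is:
\begin{equation}\label{dpp}
u=\max\big\{\Psi,\ \min\{\Phi,\ \A_ru\}\big\},
\end{equation}
where:
$$\A_ru(x)=\frac\alpha2\sup_{\bar B_r(x)}u+\frac\alpha2\inf_{\bar B_r(x)}u
+\beta\fint_{|h|<1}u\big(x+r\sigma(x)h+r^2\mathfrak b(x)\big)\,dh.$$

\begin{theorem}\label{game}
Let $2\le p\le\infty$ and let $\Psi\le\Phi$ be bounded continuous functions on
$\R^N$ that agree outside $\Omega$.
\begin{itemize}
\item[(i)] The game has a value $u_r$, and $u_r$ solves (\ref{dpp}).
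\item[(ii)] As $r\to0$, the values $u_r$ converge uniformly to the unique
continuous function $u$ such that $\Psi\le u\le\Phi$, $\Delta_pu\ge0$ in
$\{u>\Psi\}$, and $\Delta_pu\le0$ in $\{u<\Phi\}$.
\end{itemize}
\end{theorem}

In \cite{LM} one passes from the game to the differential equation, whose
solution is known to be unique. To prove Theorem \ref{main} for $p=\infty$ we
go in the opposite direction. We show that, after taking maxima over balls, a
viscosity subsolution satisfies a Wald-Bellman inequality with a fixed step.
Comparison at that level is elementary and needs no translations. The use of
maxima over balls and the discrete comparison argument are due to Armstrong and
Smart \cite{AS}. Their argument starts from comparison with cones, which is
exactly the property that was not known for general vector fields.

The key estimate (Lemma \ref{barrier}) supplies it. The Riemannian
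approximations $d_\lambda$ of $d$ are touched from above, at every point away
from the vertex, by smooth functions $\psi$ with:
\begin{equation}\label{key}
|X\psi|^2=1-\lambda|\nabla\psi|^2,\qquad
\Delta_\infty\psi\le C\lambda|\nabla\psi|^2,\qquad
\lambda|\nabla\psi|^2\to0\quad\mbox{as }\lambda\to0.
\end{equation}
No bound on $\nabla\psi$ itself, and no information on abnormal geodesics, is
needed. For finite $p$ we do not use the game to prove comparison. There, an
analogous small quantity controls the errors of the inf-convolution, once a
corrector is added to the flux (Lemma \ref{flux}).

\medskip

We close by relating viscosity solutions to two other notions.
\begin{itemize}
\item[i)] \textbf{Absolutely minimizing functions:} These are
$u\in\mathcal C(\Omega)$ whose Lipschitz constants with respect to $d$ on
$\bar V$ and on $\partial V$ agree, for every open $V\Subset\Omega$. They exist
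for Lipschitz boundary data \cite{PSSW}, and they are viscosity solutions of
$\Delta_\infty u=0$ \cite{DMV}; see also \cite{BC,W}.
\item[ii)] \textbf{Weak supersolutions:} These are functions $v$ with
$v,Xv\in L^p_{loc}(\Omega)$ and $\int|Xv|^{p-2}Xv\cdot X\psi\ge0$ for all
nonnegative $\psi\in\mathcal C_0^\infty(\Omega)$.
\end{itemize}

\begin{theorem}\label{equiv}
{\rm (i)} Every viscosity solution of $\Delta_\infty u=0$ is absolutely
minimizing. Hence the two notions coincide.

{\rm (ii)} Let $2\le p<\infty$. A locally bounded function $v$ is a viscosity
supersolution in $\Omega$ if and only if it is a weak supersolution and:
\begin{equation}\label{reg}
v(x)=\lim_{r\to0}\essinf_{B_r(x)}v\qquad\mbox{for all }x\in\Omega.
\end{equation}
\end{theorem}

The proof of (ii) follows the outline of Julin and Juutinen \cite{JJ}, who
treated constant fields, where no corrector is needed. Our methods do not cover
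the singular range $1<p<2$.

\section{The value of the game: a proof of Theorem \ref{game} (i)}

\step{1} We use the monotone iteration of \cite{LM}. Let $Tu$ denote the right
hand side of (\ref{dpp}), and put $w_0=\Psi$, $w_{n+1}=Tw_n$. Since $d$ is
geodesic, the Hausdorff distance between $\bar B_r(x)$ and $\bar B_r(y)$ is at
most $d(x,y)$. Hence each $w_n$ is continuous. The sequence increases to a
lower semicontinuous function $u_r$ with $\Psi\le u_r\le\Phi$.

Suprema and integrals commute with this increasing limit. So do infima over
$\bar B_r(x)$, because the ball is compact and the $w_n$ are continuous. Thus
$u_r=Tu_r$. Maximizers of $w_n$ and minimizers of $u_r$ over $\bar B_r(x)$ can
be selected as Borel functions of $x$ \cite[Chapter 7]{BSh}.

\step{2} Denote the positions of the token by $x_0,x_1,\ldots$ and fix $n$. Let
Player I stop at the first time $j$ with $w_{n-j}(x_j)=\Psi(x_j)$, so that
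$j\le n$. Before that time, let Player I move to a maximizer of $w_{n-j-1}$.
While the game runs we have $w_{n-j}(x_j)\le\A_rw_{n-j-1}(x_j)$. Therefore
$w_{n-j}(x_j)$ is a submartingale up to the final time $\tau$, whatever Player
II does. The payoff is at least $w_{n-\tau}(x_\tau)$. By Doob's theorem, the
lower value of the game is at least $w_n(x_0)$, and hence at least $u_r(x_0)$.

Now let Player II move to a minimizer of $u_r$ and stop as soon as $u_r=\Phi$.
Where $u_r<\Phi$ we have $u_r\ge\A_ru_r$, so $u_r(x_{j\wedge\tau})$ is a
bounded supermartingale. The payoff does not exceed its limit, also when
$\tau=\infty$. Thus the upper value is at most $u_r(x_0)$. \qed

\section{From viscosity solutions to the Wald-Bellman equation: the case
$p=\infty$}\label{secinf}

\subsection{Comparison with cones.}
For $0<\lambda\le1$, let $d_\lambda$ be the distance of the complete Riemannian
metric $(\sigma\sigma^T+\lambda I)^{-1}$. We have:
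$$\xi\cdot(\sigma\sigma^T+\lambda I)^{-1}\xi
=\min_{h\in\R^m}\Big(|h|^2+\frac1\lambda|\xi-\sigma h|^2\Big),$$
and consequently:
\begin{equation}\label{action}
d_\lambda(z,x)^2=\min\Big\{\int_0^1|h|^2
+\frac1\lambda|\gamma'-\sigma(\gamma)h|^2\,dt;\ \
\gamma(0)=z,\ \gamma(1)=x,\ h\in L^2\Big\}.
\end{equation}
Thus $d_\lambda\le d$, and $d_\lambda$ increases as $\lambda\to0$. Along a
subsequence, the minimizers $\gamma$ converge uniformly and the controls $h$
converge weakly, to a pair with $\gamma'=\sigma(\gamma)h$. Hence
$d_\lambda\to d$. By Dini's theorem the convergence is locally uniform.

\begin{lemma}\label{barrier}
Let $Q\subset\R^N$ be compact and $z\notin Q$. For every $\delta>0$ there is
$\lambda_0>0$ with the following property. If $\lambda<\lambda_0$ and $x\in Q$,
then there is a smooth function $\psi\ge d_\lambda(z,\cdot)$, defined near $x$,
such that:
$$\psi(x)=d_\lambda(z,x),\qquad|X\psi(x)|^2\ge1-\delta,\qquad
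\Delta_\infty\psi(x)\le\delta.$$
\end{lemma}

The proof is given in Section \ref{secbar}. We first draw the consequences.

\begin{lemma}\label{cones}
Let $V$ be open and bounded, $z\notin V$ and $L\ge0$. If $u$ is upper
semicontinuous on $\bar V$ and $\Delta_\infty u\ge0$ in $V$, then
$u-Ld(z,\cdot)$ attains its maximum over $\bar V$ on $\partial V$.
\end{lemma}

\begin{proof}
Suppose not, and let $f(t)=(L+\kappa)t-\kappa^2t^2$. For small $\kappa>0$ we
have $f'>0$ on $[0,1+\max_{\bar V}d(z,\cdot)]$, and the function
$g=u-f(d(z,\cdot))$ still satisfies $\max_{\bar V}g>\max_{\partial V}g$. For
small $s>0$, the set $Q=\{g\ge\max_{\bar V}g-s\}$ is a compact subset of $V$.
For all small $\lambda$, the function $u-f(d_\lambda(z,\cdot))$ attains its
maximum over $\bar V$ at some $x\in Q$.

Take $\psi$ from Lemma \ref{barrier}. Then $u-f(\psi)$ has a local maximum at
$x$, and so at that point:
$$0\le\Delta_\infty f(\psi)=(f')^3\Delta_\infty\psi+(f')^2f''|X\psi|^4
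\le(f')^2\big((L+\kappa)\delta-2\kappa^2(1-\delta)^2\big).$$
This is false for small $\delta$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{equiv} (i).} The argument is classical
\cite{ACJ}. Let $L<\infty$ be the Lipschitz constant of $u$ on $\partial V$.
Applying Lemma \ref{cones} to $\pm u$, with $z\in\partial V$, we get
$|u(x)-u(z)|\le Ld(x,z)$ for $x\in V$. Applying it again in $V\setminus\{x\}$,
with vertex $x$, we get $|u(y)-u(x)|\le Ld(x,y)$ for all $y\in\bar V$. \qed

\subsection{A proof of Theorem \ref{main} for $p=\infty$.}
The following observation is valid for all $2\le p\le\infty$. If
$V\subset\Omega$ is open and $c,c'$ are constants with $c\ge\Psi$ and
$c'\le\Phi$ in $V$, then:
\begin{equation}\label{trunc}
\Delta_p\max\{u,c\}\ge0\quad\mbox{and}\quad\Delta_p\min\{v,c'\}\le0
\qquad\mbox{in }V.
\end{equation}
Indeed, let $\phi$ touch $\max\{u,c\}$ from above at $x$. If $u(x)>c$, then
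$\phi$ touches $u$ at a point where $u>\Psi$. Otherwise $\phi$ has a local
minimum at $x$. In both cases $\Delta_p\phi(x)\ge0$. The second inequality is
symmetric.

\step{1} Here $\alpha=1$. Write $f^{[r]}(x)=\max_{\bar B_r(x)}f$ and
$f_{[r]}(x)=\min_{\bar B_r(x)}f$, and let $\rho(x)=d(x,\R^N\setminus\Omega)$.
On the compact set $\{\rho\ge r\}$ define:
$$U=\max\{u^{[r]},\Psi^{[3r]}\},\qquad V=\min\{v_{[r]},\Phi_{[3r]}\}.$$
The functions $U$ and $-V$ are upper semicontinuous. We claim that:
\begin{equation}\label{WB}
u^{[r]}\le\A_rU\quad\mbox{and}\quad v_{[r]}\ge\A_rV
\qquad\mbox{in }\{\rho>2r\}.
\end{equation}
This gives the Wald-Bellman inequalities $U\le\max\{\Psi^{[3r]},\A_rU\}$ and
$V\ge\min\{\Phi_{[3r]},\A_rV\}$.

Fix $x$ with $\rho(x)>2r$, and put $c=\Psi^{[2r]}(x)$ and
$\tilde u=\max\{u,c\}$. By (\ref{trunc}), we may apply Lemma \ref{cones} to
$\tilde u$ in $B_{2r}(x)\setminus\{x\}$, with $z=x$ and
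$L=(\tilde u^{[2r]}(x)-\tilde u(x))/(2r)$. We obtain:
$$u^{[r]}(x)\le\tilde u(x)+Lr=\frac12\big(\tilde u(x)+\tilde u^{[2r]}(x)\big).$$
For $y\in\bar B_r(x)$ we have $x\in\bar B_r(y)$ and
$\bar B_{2r}(x)\subset\bar B_{3r}(y)$, so $U(y)\ge\tilde u(x)$. Since $d$ is
geodesic, also $\sup_{\bar B_r(x)}U\ge\tilde u^{[2r]}(x)$. This proves the
first inequality in (\ref{WB}). The second one is symmetric.

\step{2} Suppose that $k=\max_{\bar\Omega}(u-v)>0$. For small $r$, the maximum
of $U-V$ over $\{\rho\ge r\}$ is at least $k$. Let $E$ be the compact set where
it is attained.

We have $V\ge\Psi_{[3r]}$ and $U\le\Phi^{[3r]}$. Once the oscillations of
$\Psi$ and $\Phi$ on balls of radius $3r$ centered in $\Omega$ are less than
$k$, it follows that $U=u^{[r]}$ and $V=v_{[r]}$ on $E$. Moreover,
$E\subset\{\rho>2r\}$ for small $r$. Otherwise, letting $r\to0$ and using
semicontinuity, we would find a point of $\partial\Omega$ with $u-v\ge k$. Fix
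such an $r$. By (\ref{WB}):
\begin{equation}\label{WB2}
U\le\A_rU\quad\mbox{and}\quad V\ge\A_rV\qquad\mbox{on }E.
\end{equation}

\step{3} We conclude as in \cite{AS}. Let $E'$ be the nonempty set of
maximizers of $U$ on $E$, and let $x\in E'$. Write
$S^+f=\sup_{\bar B_r(x)}f-f(x)$ and $S^-f=f(x)-\inf_{\bar B_r(x)}f$. Since
$U-U(x)\le V-V(x)$ on $\bar B_r(x)$, we get from (\ref{WB2}):
$$S^-U\le S^+U\le S^+V\le S^-V\le S^-U.$$
The four numbers are therefore equal. If $y$ maximizes $U$ on $\bar B_r(x)$,
then $U(y)-V(y)\ge U(x)-V(x)$, so $y\in E$ and $U(y)\le U(x)$. Hence the four
numbers vanish, and $U$ and $V$ are constant on $\bar B_r(x)$.

Thus $\bar B_r(x)\subset E'$ for every $x\in E'$. This forces $E'=\R^N$, a
contradiction. \qed

\section{Estimates on the Riemannian distances: a proof of Lemma
\ref{barrier}}\label{secbar}

In this section, $C$ depends on $\sigma$, $z$ and $Q$, but not on $\lambda$ or
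$x$. For small $\lambda$, the number $\ell=d_\lambda(z,x)$ lies in $[1/C,C]$.
Put $H(x,q)=\frac12|\sigma(x)^Tq|^2$.

\step{1} Let $\gamma:[0,\ell]\to\R^N$ be a unit speed minimizing geodesic from
$z$ to $x$. Together with its covector $q(t)$, it satisfies Hamilton's
equations:
$$\gamma'=\sigma\sigma^Tq+\lambda q,\qquad q'=-H_x(\gamma,q),\qquad
|\sigma^Tq|^2+\lambda|q|^2=1.$$
Since $|H_x|\le C|\sigma^Tq||q|\le C|q|$, Gronwall's inequality gives
$|q(\ell)|\le C|q(t)|$ on $[0,\ell]$.

We now measure the same curve in the metric with parameter $2\lambda$. Using
the control $h=\sigma^Tq$, we see that its squared speed is at most:
$$|\sigma^Tq|^2+\frac{|\lambda q|^2}{2\lambda}=1-\frac\lambda2|q|^2.$$
Hence $d_{2\lambda}(z,x)\le\ell-\frac\lambda4\int_0^\ell|q|^2\,dt$, and so:
\begin{equation}\label{small}
\lambda|q(\ell)|^2\le C\big(d_\lambda(z,x)-d_{2\lambda}(z,x)\big)\to0
\qquad\mbox{as }\lambda\to0,\mbox{ uniformly in }x\in Q.
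\end{equation}

\step{2} Following Calabi \cite{C}, put $z'=\gamma(\ell/2)$ and:
$$\psi=\frac\ell2+d_\lambda(z',\cdot).$$
Then $\psi\ge d_\lambda(z,\cdot)$, with equality at $x$. The point $z'$ is
interior to a minimizing geodesic ending at $x$, so $x$ is not in its cut
locus. Thus $\psi$ is smooth near $x$, we have $\nabla\psi(x)=q(\ell)$, and:
\begin{equation}\label{eik}
H(\cdot,\nabla\psi)+\frac\lambda2|\nabla\psi|^2=\frac12\qquad\mbox{near }x.
\end{equation}
We claim that the Euclidean Hessian $M=D^2\psi(x)$ satisfies:
\begin{equation}\label{semi}
M\le\frac C\lambda I.
\end{equation}
Let $(\tilde\gamma,h)$ be a minimizer in (\ref{action}) for the points $z',x$,
and put $k=\tilde\gamma'-\sigma(\tilde\gamma)h$. Then
$\int_0^1|h|^2+|k|^2\le C$. For $|e|\le1$, the curves $\tilde\gamma(t)\pm te$,
with the same control $h$, are competitors for the points $z',x\pm e$. For
them, $k$ is replaced by $k_\pm=k\pm k_1+k_{2,\pm}$, where:
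$$k_1=e-t\big(D\sigma(\tilde\gamma)e\big)h,\qquad|k_1|\le C|e|(1+|h|),\qquad
|k_{2,\pm}|\le C|e|^2|h|.$$
It follows that $|k_+|^2+|k_-|^2-2|k|^2\le C|e|^2(1+|h|^2+|k|^2)$. Writing
$f=d_\lambda(z',\cdot)$, we get:
$$f(x+e)^2+f(x-e)^2-2f(x)^2\le\frac C\lambda|e|^2.$$
Since $D^2(f^2)\ge2fD^2f$ and $f(x)=\ell/2$, the bound (\ref{semi}) follows.

\step{3} At the point $x$, write $q=\nabla\psi$ and $w=\sigma\sigma^Tq$. By
(\ref{ops}) we have $\Delta_\infty\psi=w\cdot(Mw+H_x)$. Differentiating
(\ref{eik}) gives $Mw+H_x=-\lambda Mq$. We use this identity twice, together
with the symmetry of $M$:
$$\Delta_\infty\psi(x)=-\lambda\,q\cdot Mw
=\lambda^2\,q\cdot Mq+\lambda\,q\cdot H_x\le C\lambda|q|^2.$$
The last inequality comes from (\ref{semi}) and $|H_x|\le C|q|$. Also,
$|X\psi(x)|^2=1-\lambda|q|^2$. In view of (\ref{small}), this proves
(\ref{key}) and the lemma. \qed

\section{From viscosity solutions to weak solutions: the case $p<\infty$}

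Let $2\le p<\infty$ and $a(\zeta)=|\zeta|^{p-2}\zeta$. Recall that:
\begin{equation}\label{mono}
\big(a(\zeta)-a(\zeta')\big)\cdot(\zeta-\zeta')\ge c_p|\zeta-\zeta'|^p,
\qquad c_p>0.
\end{equation}
We use three known facts about H\"ormander systems; see \cite{GN,CDG,HK} and
\cite[Chapter 8]{BB}.
\begin{itemize}
\item[(F1)] Smooth functions are locally dense in $W^{1,p}_X$, the space of
$v\in L^p$ with $Xv\in L^p$. The usual rules for products and truncations hold
in this space.
\item[(F2)] For each bounded set there are $\theta>1$ and $C$ such that
$\|\psi\|_{L^{\theta p}}\le C\|X\psi\|_{L^p}$ for all $\psi\in W_X^{1,p}$
supported in that set.
\item[(F3)] For each $x$ there are $s,C,\Lambda>0$ such that, for small $r$,
each weak supersolution $w\ge0$ in $B_{\Lambda r}(x)$ satisfies
$\big(\fint_{B_r(x)}w^s\big)^{1/s}\le C\essinf_{B_r(x)}w$.
\end{itemize}

\subsection{The inf-convolution.}
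Let $v$ be a bounded viscosity supersolution near the closure of a Euclidean
ball $D$, and let $D'\Subset D$ be a concentric ball. Define:
$$v_\epsilon(x)=\min_{y\in\bar D}\Big(v(y)+\frac{|x-y|^2}{2\epsilon}\Big).$$
Then $v_\epsilon$ is Lipschitz, $D^2v_\epsilon\le I/\epsilon$, and
$v_\epsilon\uparrow v$ as $\epsilon\to0$. At points of differentiability we
put:
\begin{equation}\label{notation}
q=\nabla v_\epsilon(x),\qquad y=x-\epsilon q,\qquad\omega=\epsilon|q|^2,\qquad
\zeta=\sigma(y)^Tq.
\end{equation}
The point $y$ is the minimizer, and $\omega=|x-y|^2/\epsilon$. Using $y$ as a
competitor for $v_{2\epsilon}(x)$, we find:
\begin{equation}\label{omega}
\omega\le4(v_\epsilon-v_{2\epsilon})\le4(v-v_{2\epsilon})\to0,\qquad
|\zeta-Xv_\epsilon|\le C\omega.
\end{equation}
Fix a smooth positive function $W$ on $\R^m$ that equals $1$ for $|\zeta|\le1$
and $|\zeta|^{p-2}$ for $|\zeta|\ge2$.

\begin{lemma}\label{flux}
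There are constants $K\ge1$ and $C$, depending only on $p$ and $\sigma$, with
the following property. If $0\le v\le\frac1{2K}$ and $\epsilon$ is small, then
every Lipschitz function $\psi\ge0$ with compact support in $D'$ satisfies:
\begin{equation}\label{weak}
\int a(\zeta)\cdot X\psi+K\int\epsilon\,\omega W(\zeta)\,q\cdot\nabla\psi
\ge-C\int\psi\big(\omega W(\zeta)+\sqrt\epsilon\,|\zeta|^{p-1}\big).
\end{equation}
\end{lemma}

The second integral contains the corrector. We prove the lemma in Section
\ref{secflux}. Note that its hypothesis gives $\omega\le1/K\le1$, and hence
$\sqrt\epsilon\,|q|\le1$.

\subsection{A proof of Theorem \ref{equiv} (ii).}
Let $v$ be a viscosity supersolution. The assertions are local, and they are
invariant under adding constants and multiplying by positive constants. We may
thus assume the hypotheses of Lemma \ref{flux}.

\step{1} Let $k\le1$ and $\eta\in\mathcal C_0^\infty(D';[0,1])$. Test
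(\ref{weak}) with $\psi=\eta^p(k-v_\epsilon)_+$. We have
$a(\zeta)\cdot Xv_\epsilon\ge|\zeta|^p-C|\zeta|^{p-1}$, and
$\epsilon\omega Wq\cdot\nabla v_\epsilon=\omega^2W\ge0$. Hence:
$$\int_{\{v_\epsilon<k\}}\eta^p|\zeta|^p\le C(1+\|\nabla\eta\|_\infty)
\int_{\{v_\epsilon<k\}}\eta^{p-1}(1+|\zeta|)^{p-1}.$$
By Young's inequality and (\ref{omega}), with $C$ independent of $\epsilon$:
\begin{equation}\label{cacc}
\int_{\{v_\epsilon<k\}}\eta^p\big(|\zeta|^p+|Xv_\epsilon|^p\big)\le
C(1+\|\nabla\eta\|_\infty)^p\,\big|\{v_\epsilon<k\}\cap\supp\eta\big|.
\end{equation}
Taking $k=1$, we see that $\zeta$ and $Xv_\epsilon$ are bounded in
$L^p_{loc}(D')$. Therefore $Xv\in L^p_{loc}(D')$.

By (\ref{omega}) and bounded convergence, $\omega\to0$ in $L^s(D')$ for each
finite $s$. Thus $\omega W(\zeta)\to0$ in $L^1_{loc}$, and
$\zeta-Xv_\epsilon\to0$ in $L^p$. It now follows from (\ref{weak}) that:
\begin{equation}\label{weak2}
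\liminf_{\epsilon\to0}\int a(\zeta)\cdot X\psi_\epsilon\ge0,
\end{equation}
whenever the functions $\psi_\epsilon\ge0$ are supported in a fixed compact
subset of $D'$, and
$\|\psi_\epsilon\|_\infty+\sqrt\epsilon\,\|\nabla\psi_\epsilon\|_\infty$ stays
bounded.

\step{2} We show that $\zeta\to Xv$ locally in measure, by a truncation
argument of Boccardo-Murat type \cite{BM}. Fix $\eta$ as above and
$0<\kappa<1$. By (F1), there is a smooth $w$ with:
$$\|w-v\|_{L^p(\supp\eta)}+\|Xw-Xv\|_{L^p(\supp\eta)}\le\kappa^2.$$
Put $g_\epsilon=(w+\kappa-v_\epsilon)_+$ and $E_\epsilon=\{g_\epsilon>0\}$. On
$E_\epsilon$, the difference between $Xg_\epsilon$ and $Xw-\zeta$ tends to $0$
in $L^p$. Use (\ref{mono}), and (\ref{weak2}) with
$\psi_\epsilon=\eta g_\epsilon$, to obtain:
$$c_p\int_{E_\epsilon}\eta\,|Xw-\zeta|^p\le\int\eta\,a(Xw)\cdot Xg_\epsilon
+\int g_\epsilon\,a(\zeta)\cdot X\eta+o(1).$$
On $\supp\eta$, the functions $g_\epsilon$ converge in $L^p$ to
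$g=(w+\kappa-v)_+$, and $Xg_\epsilon$ converge to $Xg$ weakly in $L^p$. Since
$|Xg|\le|Xw-Xv|$, the upper limit of the right hand side is at most $C\kappa$,
with $C$ independent of $\kappa$.

The set $\supp\eta\setminus E_\epsilon$ is contained in $\{v-w\ge\kappa\}$, so
its measure is at most $\kappa^p$. As $\kappa$ is arbitrary, $\zeta\to Xv$ in
measure on $\{\eta=1\}$. Consequently $a(\zeta)\to a(Xv)$ weakly in
$L^{p/(p-1)}_{loc}$. Applying (\ref{weak2}) to a fixed smooth $\psi$, we
conclude that $v$ is a weak supersolution.

\step{3} We prove (\ref{reg}). One inequality is the lower semicontinuity of
$v$. For the other, assume that $v\ge c$ a.e.\ in a Euclidean ball
$D_0\Subset D'$ with center $x$ and radius $R$. We must show that $v(x)\ge c$.

We run De Giorgi's iteration on $v_\epsilon$. Fix $\delta>0$. Let $D_j$ be the
concentric ball of radius $R(1+2^{-j})/2$, and put:
$$k_j=c-2\delta+2^{-j}\delta,\qquad\mu_j=|\{v_\epsilon<k_j\}\cap D_j|.$$
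Take cutoffs $\eta_j$ supported in $D_j$, equal to $1$ on $D_{j+1}$, with
$|\nabla\eta_j|\le C2^j$. Applying (F2) and (\ref{cacc}) to
$\eta_j(k_j-v_\epsilon)_+$, we get:
$$(2^{-j-1}\delta)^p\,\mu_{j+1}^{1/\theta}\le C\,2^{jp}\mu_j.$$
Since $\theta>1$, we have $\mu_j\to0$ provided that $\mu_0$ is below a
threshold independent of $\epsilon$. But $\mu_0\to0$ as $\epsilon\to0$, because
$v_\epsilon\uparrow v\ge c$ a.e.\ in $D_0$. As $v_\epsilon$ is continuous, it
follows that $v(x)\ge v_\epsilon(x)\ge c-2\delta$.

\step{4} Conversely, let $v$ be a weak supersolution satisfying (\ref{reg}).
Then $v$ is lower semicontinuous. Suppose that $v-\phi$ has a strict local
minimum $0$ at $x$, and that $\Delta_p\phi>0$ in a small ball around $x$. For
small $\delta>0$, the function $\psi=(\phi+\delta-v)_+$ has compact support in
this ball, and:
$$\int a(X\phi)\cdot X\psi\le0\le\int a(Xv)\cdot X\psi.$$
By (\ref{mono}) and (F2), $\psi=0$ a.e. Now (\ref{reg}) gives
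$v(x)\ge\phi(x)+\delta$, a contradiction. \qed

\subsection{A proof of Theorem \ref{main} for $p<\infty$.}
For a ball $D\Subset\Omega$, define:
$$u_D=\max\{u,\sup_D\Psi\},\qquad v_D=\min\{v,\inf_D\Phi\}.$$
By (\ref{trunc}) and Theorem \ref{equiv} (ii), both $-u_D$ and $v_D$ are weak
supersolutions in $D$ that satisfy (\ref{reg}).

\step{1} Fix $k>0$. The function $\psi=(u-v-k)_+$ has compact support in
$\Omega$. Cover this support by finitely many balls $D\Subset\Omega$ on which
$\Psi$ and $\Phi$ oscillate by less than $k$, and let $\{\eta_D\}$ be a
subordinate partition of unity.

In such a ball, $v\ge v_D\ge\inf_D\Psi$ and $u\le u_D\le\sup_D\Phi$. Hence at
any point where $u-v>k$ or $u_D-v_D>k$, we have $u_D=u$ and $v_D=v$. It follows
that $\psi=(u_D-v_D-k)_+$ in $D$, so $\psi\in W_X^{1,p}$. It also follows that,
a.e.\ on $\{\psi>0\}$, the field $G=a(Xu_D)-a(Xv_D)$ does not depend on the
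choice of $D$.

Test both weak inequalities with $\eta_D\psi$ and sum over $D$. By
(\ref{mono}):
$$c_p\int|X\psi|^p\le\int_{\{\psi>0\}}G\cdot X\psi\le0.$$
By (F2), $\psi=0$ a.e. Since $k$ is arbitrary, $u\le v$ a.e.\ in $\Omega$.

\step{2} Suppose that $u(x)-v(x)=3\delta>0$ at some $x\in\Omega$. Since
$\Psi(x)\le v(x)$ and $u(x)\le\Phi(x)$, there is a ball $D$ around $x$ with
$\sup_D\Psi<u(x)-\delta$ and $\inf_D\Phi>v(x)+\delta$.

Apply (F3) to $w=v_D-\essinf_{B_{\Lambda r}(x)}v_D$. By (\ref{reg}), the right
hand side of (F3) tends to $0$ with $r$. Thus the set
$\{v_D<v(x)+\delta\}=D\cap\{v<v(x)+\delta\}$ has density $1$ at $x$ with
respect to the balls $B_r(x)$. In the same way, $\{u>u(x)-\delta\}$ has density
$1$ at $x$. Hence $u>v$ on a set of positive measure, contradicting Step 1.
\qed

\section{The corrected flux: a proof of Lemma \ref{flux}}\label{secflux}

Let $a_{ij}=\partial_ja_i(\zeta)$ and $W_j=\partial_jW(\zeta)$. The matrix
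$(a_{ij})$ is symmetric, with eigenvalues between $|\zeta|^{p-2}$ and
$(p-1)|\zeta|^{p-2}$. Hence there are bounded continuous functions
$t_i(\zeta)$, vanishing for $|\zeta|\le1$, such that $\sum_ia_{ij}t_i=W_j$.
Also, $|a_{ij}|+|W_j|\le CW$. Below, the indices $i,j$ are summed from $1$ to
$m$ when repeated.

\step{1} We first compute with a smooth function $w$ in place of $v_\epsilon$.
We assume that $M=D^2w\le I/\epsilon$ and $\epsilon|\nabla w|^2\le1/K$, and we
define $q,y,\omega,\zeta$ from $w$ by (\ref{notation}). The Jacobian matrix of
$x\mapsto y$ is $J=I-\epsilon M\ge0$. Put:
$$s_i=\sigma_i(y),\qquad b_i=D\sigma_i(y)^Tq,\qquad
c_i=\frac{\sigma_i(x)-\sigma_i(y)}\epsilon,\qquad
e_i=\frac12\big(c_i-b_i+K\omega\,t_i\,q\big).$$
Since $K\omega\le1$, we have $|b_i|+|c_i|+|e_i|\le C|q|$, with $C$ independent
of $K$. The corrected flux is:
$$F=\sigma(x)a(\zeta)+K\epsilon\,\omega W(\zeta)\,q.$$
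We have $\nabla\zeta_j=Ms_j+Jb_j$ and $\sigma_i(x)=s_i+\epsilon c_i$. By the
symmetry of $(a_{ij})$ and of $M$:
\begin{equation}\label{div1}
\begin{split}
\dv\big(\sigma(x)a(\zeta)\big)={}&a_i\dv\sigma_i(x)
+a_{ij}\big(s_i\cdot Ms_j+s_i\cdot b_j\big)\\
&+\epsilon\,a_{ij}\big((c_i-b_i)\cdot Ms_j+c_i\cdot Jb_j\big).
\end{split}
\end{equation}
Next, $\epsilon\dv q=N-\tr J$ and $\nabla\omega=2(I-J)q$. Therefore:
\begin{equation}\label{div2}
\dv(\epsilon\,\omega Wq)=\omega W(N+2-\tr J)-2\epsilon W\,q\cdot Jq
+\epsilon\,\omega W_j\,q\cdot(Ms_j+Jb_j).
\end{equation}

\step{2} With $z_i=s_i+\epsilon e_i$, define:
\begin{equation}\label{R}
\begin{split}
R&=a_i\dv\sigma_i(y)+a_{ij}\big(z_i\cdot Mz_j-\epsilon\,e_i\cdot e_j
+s_i\cdot b_j\big)\\
&=a_i\dv\sigma_i(y)+a_{ij}\big(s_i\cdot Ms_j+s_i\cdot b_j
+2\epsilon\,e_i\cdot Ms_j-\epsilon\,e_i\cdot Je_j\big).
\end{split}
\end{equation}
The vectors $e_i$ were chosen so that all terms containing $Ms_j$ cancel in
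$\dv F-R$. Indeed, by (\ref{div1}), (\ref{div2}) and (\ref{R}):
\begin{equation*}
\begin{split}
\dv F-R={}&a_i\big(\dv\sigma_i(x)-\dv\sigma_i(y)\big)+K(N+2)\omega W
-K\omega W\tr J-2K\epsilon W\,q\cdot Jq\\
&+\epsilon\,a_{ij}\big(c_i\cdot Jb_j+e_i\cdot Je_j\big)
+K\epsilon\,\omega W_j\,q\cdot Jb_j.
\end{split}
\end{equation*}
Since $J\ge0$, we have $|\xi\cdot J\xi'|\le|\xi||\xi'|\tr J$ for all vectors
$\xi,\xi'$. So the second line is at most $C_1\omega W\tr J$, with $C_1$
independent of $K$. We fix $K=\max\{C_1,1\}$. As
$|x-y|=\sqrt{\epsilon\omega}\le\sqrt\epsilon$, we arrive at:
\begin{equation}\label{divF}
\dv F\le R+C\big(\omega W(\zeta)+\sqrt\epsilon\,|\zeta|^{p-1}\big).
\end{equation}

\step{3} Now let $x\in D'$ be a point of twice differentiability of
$v_\epsilon$, and compute $R$ from $q=\nabla v_\epsilon(x)$ and
$M=D^2v_\epsilon(x)$. We claim that $R\le0$.

For small $\epsilon$ the minimizer $y$ lies in $D$. For small $h,k\in\R^N$:
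\begin{equation*}
\begin{split}
v(y+k)&\ge v_\epsilon(x+h)-\frac{|x+h-y-k|^2}{2\epsilon}\\
&=v(y)+q\cdot k+\frac12\Big(h\cdot Mh-\frac{|h-k|^2}\epsilon\Big)+o(|h|^2).
\end{split}
\end{equation*}
Fix $\delta>0$. Since $M-\delta I<I/\epsilon$, the formula:
\begin{equation}\label{Y}
k\cdot Yk=\max_{h\in\R^N}\Big(h\cdot(M-\delta I)h-\frac{|h-k|^2}\epsilon\Big)
\end{equation}
defines a symmetric matrix $Y$, and the maximizer $h$ depends linearly on $k$.
Hence $v(y+k)\ge v(y)+q\cdot k+\frac12k\cdot Yk+o(|k|^2)$. The supersolution
inequality for $v$ at $y$ reads:
$$a_i\dv\sigma_i(y)+a_{ij}\big(s_i\cdot Ys_j+s_i\cdot b_j\big)\le0.$$
Write the nonnegative matrix $(a_{ij})$ as a sum of matrices $(\xi_i\xi_j)$.
Using (\ref{Y}) with $k=\xi_is_i$ and $h=\xi_iz_i$, we get:
$$a_{ij}\,s_i\cdot Ys_j\ge
a_{ij}\big(z_i\cdot(M-\delta I)z_j-\epsilon\,e_i\cdot e_j\big).$$
Letting $\delta\to0$ gives $R\le0$.

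\step{4} Keep $\epsilon$ fixed and apply (\ref{divF}) to the mollifications $w$
of $v_\epsilon$. They satisfy the assumptions of Step 1 in $D'$. Their
gradients are uniformly bounded, and their gradients and Hessians converge
a.e.\ to those of $v_\epsilon$.

The quantity $R$ is a continuous function of $(x,q,M)$. By the first line of
(\ref{R}) and the bound $M\le I/\epsilon$, it is bounded above uniformly in the
mollification parameter. Fatou's lemma, Alexandrov's theorem and Step 3 yield
$\limsup\int\psi R\le0$. Multiply (\ref{divF}) by $\psi$, integrate by parts,
and pass to the limit in the other terms by bounded convergence. The result is
(\ref{weak}). \qed

\section{Convergence of the game values: a proof of Theorem \ref{game} (ii)}

The following expansion is proved in the Appendix.

\begin{lemma}\label{mean}
Let $\phi\in\mathcal C^2$, and assume that $X\phi(x)\ne0$ or that $p=2$. Then,
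uniformly in a neighborhood of $x$:
$$\A_r\phi=\phi+\frac{r^2}2\Big(\alpha\,\frac{\Delta_\infty\phi}{|X\phi|^2}
+\frac\beta{m+2}\,\Delta_2\phi\Big)+o(r^2),$$
where the first term in parentheses is omitted for $p=2$. The expression in
parentheses is a positive multiple of $\Delta_p\phi$.
\end{lemma}

We use the method of Barles and Souganidis \cite{BS}. Put:
$$\bar u(x)=\limsup_{r\to0,\ x'\to x}u_r(x'),\qquad
\underline u(x)=\liminf_{r\to0,\ x'\to x}u_r(x').$$
Then $\Psi\le\underline u\le\bar u\le\Phi$, so the two limits agree outside
$\Omega$.

Let $\bar u(x)>\Psi(x)$, and let $\bar u-\phi$ have a strict local maximum at
$x$. If $p>2$ and $X\phi(x)=0$, then $\Delta_p\phi(x)=0$. Otherwise, choose a
sequence $r\to0$ and points $x_r\to x$ such that $u_r(x_r)\to\bar u(x)$, and
such that $x_r$ maximizes $u_r-\phi$ on a fixed neighborhood of $x$ up to an
error $r^3$. Eventually $u_r(x_r)>\Psi(x_r)$, so (\ref{dpp}) gives
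$u_r(x_r)\le\A_ru_r(x_r)$. Hence $\phi(x_r)\le\A_r\phi(x_r)+r^3$, and Lemma
\ref{mean} yields $\Delta_p\phi(x)\ge0$.

In the same way, $\Delta_p\underline u\le0$ wherever $\underline u<\Phi$.
Theorem \ref{main} now gives $\bar u\le\underline u$. Thus $u_r$ converges
uniformly to a continuous function with the asserted properties. Its uniqueness
also follows from Theorem \ref{main}. \qed

\section{Appendix: a proof of Lemma \ref{mean}}

\step{1} We have $\fint_{|h|<1}h_ih_j\,dh=\delta_{ij}/(m+2)$. By Taylor's
formula and the choice of $\mathfrak b$, the integral in $\A_r\phi$ equals
$\phi+\frac{r^2}{2(m+2)}\Delta_2\phi+o(r^2)$.

\step{2} Let $G=|X\phi|$, assume that $G(x)>0$, and put $\nu=X\phi(x)/G(x)$. A
maximizer of $\phi$ on $\bar B_r(x)$ is the endpoint of a curve
$\gamma:[0,r]\to\R^N$ from $x$, with $\gamma'=\sigma(\gamma)h$ and $|h|\le1$.
Along any such curve:
$$\phi(\gamma(r))-\phi(x)=\int_0^rX\phi(\gamma)\cdot h\,dt
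=G(x)\int_0^r\nu\cdot h\,dt+O(r^2).$$
Comparing the optimal control with $h\equiv\nu$, we get
$\int_0^r|h-\nu|^2\le2\int_0^r(1-\nu\cdot h)\le Cr^2$. Hence
$\gamma(t)=x+t\sigma(x)\nu+O(r^{3/2})$, and:
$$\max_{\bar B_r(x)}\phi-\phi(x)\le\int_0^rG(\gamma)\,dt
=rG(x)+\frac{r^2}2\,\nu\cdot XG(x)+o(r^2).$$
The control $h\equiv\nu$ attains this value up to $o(r^2)$. All errors are
locally uniform in $\{G>0\}$, and $\nu\cdot XG=\Delta_\infty\phi/G^2$ at $x$.
Applying the same expansion to $-\phi$ and combining with Step 1, we obtain the
formula of the lemma. Finally, for $p<\infty$ the expression in parentheses
equals:
$$\frac1{p+m}\Big(\Delta_2\phi+(p-2)\frac{\Delta_\infty\phi}{|X\phi|^2}\Big)
=\frac{|X\phi|^{2-p}}{p+m}\,\Delta_p\phi.\qed$$

\end{document}
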